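\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,tikz}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{Remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\T}{\mathsf{T}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ram}{ram}
\DeclareMathOperator{\Fan}{Fan}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Conf}{Conf}
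\DeclareMathOperator{\Loc}{Loc}

\title{Higher laminations from affine Hecke algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every simply connected simple group $G$ and every punctured surface, we describe the positive integral higher laminations of Fock, Goncharov and Shen as graphs modulo local moves. The edges are labeled by simple reflections of the affine Weyl group. The description is equivariant under the mapping class group, and the classes of graphs index a basis of functions on the character variety of the dual group. It rests on a completeness theorem for the moves, valid for all Kac--Moody Weyl groups. Fock, Tatitscheff and Thomas conjectured completeness for arbitrary configurations of flags. We disprove this, and prove it for general configurations and a combinatorially defined class of minimal graphs.
\end{abstract}

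\section{Introduction}

Multicurves on a surface index a basis of the functions on its $\mathrm{SL}_2$-character variety. Fock and Goncharov \cite{FG} proposed that in higher rank this role is played by the integral tropical points of a moduli space $\cA_{G,\Sigma}$, known as \emph{higher laminations}. They are defined by coordinates attached to triangulations, and one would like to draw them on the surface, as one draws multicurves.

For $\mathrm{SL}_3$ this is achieved by Kuperberg's webs \cite{Kup,FKK,DS}, and for $\mathrm{SL}_4$ on a disc by hourglass plabic graphs modulo moves \cite{GPPSS}. Le \cite{Le} and Goncharov--Shen \cite{GS} described higher laminations by configurations in affine buildings and affine Grassmannians. The latter authors also singled out the set $\cA^+_{G,\Sigma}(\Z^t)$ of \emph{positive} tropical points, which indexes a basis of functions on the character variety of the Langlands dual group $G^\vee$. These descriptions do not provide graphs or moves.

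Fock, Tatitscheff and Thomas \cite{FTT} suggested another approach. They compute the state sum of a finite Hecke algebra by counting ``minimal'' graphs labeled by simple reflections, and they propose that the same graphs for an affine Weyl group should be higher laminations. They list three difficulties: there is no simple criterion for minimality, the completeness of their moves is a conjecture, and the affine state sum diverges. In this paper we carry out their proposal.

\bigskip
The graphs in question have trivalent vertices, called ramification points, and vertices representing braid relations. Following \cite{CZ} we call them \emph{weaves}. In Section~\ref{Sec:tight} we call a weave \emph{tight} if it can be cut into elementary pieces along successive arcs, each of which crosses a reduced word. This condition makes sense for any Coxeter group, and it implies minimality whenever flags are defined.

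A weave on a disc with boundary word $\beta$ determines a subset of the variety $X(\beta)$ of closed galleries of flags of type $\beta$. We call the weave \emph{open} if this subset has non-empty interior. Our first result is the following (see Proposition~\ref{Prop:counter} and Theorem~\ref{Thm:disc}).

\begin{mainthm}
The completeness conjecture of \cite{FTT} is false in type $A_2$. However, for every Kac--Moody Weyl group and every word $\beta$, the open tight weaves with boundary $\beta$, modulo the moves of \cite{FTT}, are in bijection with the irreducible components of $X(\beta)$.
\end{mainthm}

Here and below the Whitehead move is applied only between tight weaves, and the other moves are applied freely (Definition~\ref{Def:equiv}).

The closest earlier result is that \emph{Demazure} weaves with the same boundary are related by moves \cite{CGGS,CGGLSS}. There the variety is irreducible and there is a single class. Higher laminations need the reducible case, where the number of classes is a tensor product multiplicity and the weaves have strands that turn back.

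In Section~\ref{Sec:surfaces} we define a higher lamination on a ciliated surface to be a class of tight weaves with the largest possible number $d$ of ramification points. No triangulation is fixed in this definition. Write $Q=q^{1/2}-q^{-1/2}$ for the parameter of the Hecke algebra. We obtain (see Theorem~\ref{Thm:surface}):

\begin{mainthm}
Let $W$ be a finite or affine Weyl group. A higher lamination assigns an element of $W$ to every oriented edge of every triangulation. For a given triangulation, the number of higher laminations with given labels is the coefficient of $Q^d$ in the corresponding term of the Hecke state sum.
\end{mainthm}

Thus the top degree part of the divergent affine state sum is a set with an action of the mapping class group. In Section~\ref{Sec:affine} we call an affine lamination \emph{dominant} if its labels are longest elements of double cosets of the finite Weyl group. Combining the above with \cite{GS} gives our main result (see Theorem~\ref{Thm:main}).

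\begin{mainthm}
Let $G$ be a simply connected simple group with root system $\Phi$, and let $\Sigma$ have genus $g$ and $k\geq1$ punctures, with $2g-2+k>0$. The dominant classes of tight affine weaves on $\Sigma$ with $|\Phi|(2g-2+k)$ ramification points are in canonical bijection with $\cA^+_{G,\Sigma}(\Z^t)$. The bijection is equivariant under the mapping class group. These classes index a basis of the functions on the $G^\vee$-character variety of $\Sigma$.
\end{mainthm}

\paragraph{Notations.}
Throughout, $(W,S)$ is the Weyl group of a generalized Cartan matrix, $l$ is its length function and $m_{sr}$ is the order of $sr$. A reduced word for $w$ is written $\underline w$. Varieties are complex and carry the Zariski topology.

\section{Preliminaries}

\subsection{Hecke algebras and flags}

The Hecke algebra has a basis $(h_w)_{w\in W}$ over $\Z[Q]$, with
\begin{equation}\label{Eq:hecke}
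h_wh_s=h_{ws}\quad\text{if } ws>w,\qquad h_wh_s=h_{ws}+Qh_w\quad\text{if } ws<w.
\end{equation}
The trace $\tr$ is the coefficient of $h_e$. For a word $\beta=s_1\cdots s_n$ we put $h_\beta=h_{s_1}\cdots h_{s_n}$. The structure constants are $c_{xyz}=\tr(h_xh_yh_z)\in\mathbb N[Q]$.

Let $\cG$ be the complex Kac--Moody group, $H$ its maximal torus and $\cB$ its flag variety, with base flag $F_*$. The relative position of two flags is $\delta(F,F')\in W$. A \textbf{gallery} of type $s_1\cdots s_n$ is a sequence of flags with $\delta(F_{j-1},F_j)=s_j$. The \textbf{$s$-panel} of $F$ consists of the $F'$ with $\delta(F,F')\in\{e,s\}$. We use the following standard facts \cite{Kum,Ron}.

\begin{itemize}
\item[(F1)] Two flags are in position $w$ if and only if they are joined by a gallery of type $\underline w$, and this gallery is unique. The group $\cG$ is transitive on such pairs.
\item[(F2)] A unipotent group $U_w$ of dimension $l(w)$ fixes $F_*$ and acts simply transitively on the flags in position $w$ from it. The function $\delta$ is lower semicontinuous for the Bruhat order.
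\item[(F3)] An $s$-panel contains a unique flag $p$ nearest to a given flag $O$, called the \emph{projection} of $O$. Its other flags $F$ satisfy $\delta(O,F)=\delta(O,p)s>\delta(O,p)$. If a panel contains two $H$-fixed flags, then $H$ is transitive on its remaining flags.
\end{itemize}

We regard a $\cG$-stable set of configurations of flags as a subset of a finite-dimensional variety by requiring one of the flags to be $F_*$. If a second flag is in constant position $w$ from the first, (F2) gives a decomposition
\begin{equation}\label{Eq:product}
X\simeq U_w\times Y,
\end{equation}
where $Y$ is the locus on which these two flags are $F_*$ and $wF_*$. Exchanging the roles of the two flags therefore gives an isomorphic variety. In particular it does not matter which flag of a gallery is normalized. The stabilizer of $F_*$ is connected, so it preserves each irreducible component.

We write $X(\beta)$ for the variety of closed galleries of type $\beta$. For $\beta=\underline x\,\underline y\,\underline z$ it is, by (F1), the variety $X(x,y,z)$ of triples of flags with successive positions $x,y,z$.

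\subsection{Weaves and moves}

A \textbf{weave} on a surface is an embedded graph, possibly with closed loops, whose edges are labeled by $S$. It avoids the marked points and meets the boundary transversally. Its interior vertices are of two kinds:
\begin{itemize}
\item \emph{ramification points}, with three edges carrying the same label;
\item \emph{braid vertices}, with $2m_{sr}<\infty$ edges labeled alternately $s$ and $r$.
\end{itemize}
The number of ramification points of $\Gamma$ is $\ram(\Gamma)$. An arc transverse to $\Gamma$ reads a word in $S$, and we call the arc \textbf{reduced} if this word is reduced.

A \textbf{valid configuration} assigns a flag to each face of $\Gamma$, so that the flags on the two sides of an edge labeled $s$ are in position $s$. Suppose that $\Gamma$ lies in a disc and has boundary word $\beta$. We write $M(\Gamma)$ for the variety of valid configurations and $X(\Gamma)$ for its image in $X(\beta)$. We say that $\Gamma$ \emph{carries} the galleries in $X(\Gamma)$. As in \cite{FTT}, $\Gamma$ is \textbf{minimal} if $M(\Gamma)\to X(\beta)$ is injective.

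A sequence of words, each obtained from the previous one by a braid move or by a contraction $ss\to s$, describes a weave in a rectangle, which we call a \emph{film}. A \emph{braid film} uses only braid moves between reduced words.

For $s\ne r$ with $m_{sr}<\infty$, let $u=rsr\cdots$ be the alternating word of length $m_{sr}-1$, and let $s'$ be the letter for which $su\to us'$ is a braid move. The moves of \cite{FTT}, which are modeled on Soergel calculus \cite{EW}, are the following. They are performed in either direction, inside a disc without marked points.
\begin{itemize}
\item[(M1)] (Whitehead move.) Contract an edge joining two distinct ramification points, and expand the resulting vertex in the other direction.
\item[(M2)] Replace the film $su\to us'\to su$ by parallel strands.
\item[(M3)] Replace the film $ssu\to su\to us'$ by the film $ssu\to sus'\to us's'\to us'$.
\item[(M4)] Replace by parallel strands a braid film from a word to itself whose letters lie in a finite standard parabolic subgroup of rank three.
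\end{itemize}
Modulo (M2), finitely many instances of (M4) generate all of them. We use Tits' theorem in the following form \cite[Theorem 2.17]{Ron}.

\begin{thm}[Tits]\label{Thm:Tits}
Two reduced words for the same element are joined by a braid film, which is unique up to isotopy, (M2) and (M4).
\end{thm}

\begin{lemma}\label{Lem:exact}
The two sides of each of the moves (M2), (M3), (M4) are minimal and carry the same galleries.
\end{lemma}

\begin{proof}
In a film, the first gallery determines the next ones by (F1). A braid move can always be performed, and a contraction can be performed when the two flags that become adjacent are distinct. For (M2) and (M4), the last gallery equals the first by (F1).

For (M3), the boundary consists of galleries of types $ssu$ and $us'$ with the same ends. These ends are in position $us'$. If the contraction in either film were impossible, they would be in position $u$. So both films carry all of $X(\beta)$.
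\end{proof}

\section{Definition of tight weaves and first properties}\label{Sec:tight}

\subsection{Tightness}

A weave in a disc is \emph{elementary} if it is empty, a single arc, or a single vertex with all its edges running to the boundary.

\begin{definition}
A weave in a disc is \textbf{tight} if it is elementary or, recursively, if some reduced chord cuts it into two tight weaves.
\end{definition}

For instance a braid film is tight: cut along the intermediate words, then separate the parallel strands by chords that cross nothing.

\begin{definition}\label{Def:equiv}
Two weaves are \textbf{equivalent}, written $\Gamma\sim\Gamma'$, if they are related by a sequence of isotopies, moves (M2)--(M4), and moves (M1) between tight weaves.
\end{definition}

Equivalence preserves $\ram$. If a reduced chord cuts a weave into two tight pieces, an equivalence of one piece is an equivalence of the whole.

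\begin{prop}\label{Prop:tight}
A tight weave $\Gamma$ with boundary word of length $n$ is minimal, and $M(\Gamma)$ is non-empty and irreducible of dimension $(n+\ram(\Gamma))/2$. If a reduced chord cuts $\Gamma$ into tight weaves $\Gamma_1,\Gamma_2$, the restrictions $M(\Gamma)\to M(\Gamma_i)$ are surjective.
\end{prop}

\begin{proof}
For the elementary weaves, $M(\Gamma)$ is a point, $\C$, $\C\times\C^*$ or $\C^{m_{sr}}$, and the claims hold.

Let a chord with word $\underline w$ cut $\Gamma$ into tight weaves $\Gamma_1$ and $\Gamma_2$. By (F1) the boundary gallery determines the gallery along the chord, so minimality follows by induction. Normalize the flag at one end of the chord. Then \eqref{Eq:product} gives
\begin{equation}\label{Eq:glue}
M(\Gamma_i)\simeq U_w\times Y_i,\qquad M(\Gamma)\simeq U_w\times Y_1\times Y_2 .
\end{equation}
By induction each $Y_i$ is non-empty and irreducible. The boundary lengths satisfy $n_1+n_2=n+2l(w)$, which gives the dimension.
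\end{proof}

By Lemma~\ref{Lem:exact}, every weave equivalent to a tight one is minimal. Hence our equivalences are also equivalences in the sense of \cite{FTT}.

Let $\varepsilon$ be an edge joining distinct ramification points $v,v'$. At each of them there is a third face, opposite to $\varepsilon$. We call a valid configuration \emph{regular at $\varepsilon$} if the flags of these two faces differ. The four flags around $\varepsilon$ lie in one panel, so such a configuration remains valid after the Whitehead move at $\varepsilon$.

\begin{lemma}\label{Lem:regular}
If $\Gamma$ is tight, the configurations regular at $\varepsilon$ form a dense open subset of $M(\Gamma)$.
\end{lemma}

\begin{proof}
Since $M(\Gamma)$ is irreducible, it suffices to find one regular configuration. The weave is not elementary, so we can cut it along a reduced chord into two tight weaves. If the chord misses $\varepsilon$, we conclude by induction and the surjectivity in Proposition~\ref{Prop:tight}.

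Otherwise the chord crosses $\varepsilon$ exactly once, because a gallery of reduced type does not repeat a flag. So it separates $v$ from $v'$. Take a valid configuration in which the chord runs from $F_*$ to $wF_*$. All flags along the chord are then $H$-fixed, including the two flags beside $\varepsilon$. We may therefore act by $H$ on the side of $v$ alone. By (F3) this moves the third flag at $v$, while the third flag at $v'$ stays fixed.
\end{proof}

\begin{coro}\label{Coro:invariant}
Equivalent tight weaves in a disc have the same closure $\overline{X(\Gamma)}\subset X(\beta)$.
\end{coro}

\begin{proof}
The moves (M2)--(M4) preserve $X(\Gamma)$ by Lemma~\ref{Lem:exact}. For (M1), apply Lemma~\ref{Lem:regular} to both weaves.
\end{proof}

\subsection{Fans}

Let $O,F,F'$ be flags with $\delta(F,F')=t\in S$. We define a weave $\Delta(O;F,F')$ on a triangle with apex $O$ and base $FF'$. Let $p$ be the projection of $O$ to the panel of the base, and let $y=\delta(O,p)$. Draw parallel strands with word $\underline y$ around the apex. Between them and the base, draw the \emph{one-color weave of the triple} $(p,F,F')$. This is a ramification point if the three flags are distinct. Otherwise it is an arc joining the base to the side whose flag differs from $p$.

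The side $OF$ now reads $\underline y$ if $F=p$ and $\underline y\,t$ otherwise, which is a reduced word for $\delta(O,F)$. The same holds for $OF'$. To obtain any other reduced words on these two sides, we attach braid films.

The weave $\Delta(O;F,F')$ is tight. Its construction uses only the relative positions of the three flags, and by (F1) and (F3) it carries every triple with these positions. For fixed words on the sides, its class does not depend on the choices. Indeed, we change $\underline y$ by inserting a braid film and its inverse, and Theorem~\ref{Thm:Tits} then compares the films on the sides.

Let $\gamma=(F_0,\dots,F_n=F_0)$ be a closed gallery of type $\beta=s_1\cdots s_n$. The \textbf{fan} $\Fan_i(\gamma)$ is the tight weave obtained by gluing the triangles $\Delta(F_i;F_{j-1},F_j)$ in cyclic order. The two triangles whose base ends at the apex are single strands. By Theorem~\ref{Thm:Tits}, the class of the fan does not depend on the words chosen on its chords. It depends only on the sequence $(\delta(F_i,F_j))_j$.

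Fans are the graphical form of Deodhar's decomposition \cite{Deo}; compare \cite{FTT,CGGS}.

\begin{prop}\label{Prop:fans}
There are finitely many fans $\Gamma_a$ based at the vertex $0$ such that
\[
X(\beta)=\bigsqcup_a X(\Gamma_a),\qquad \tr(h_\beta)=\sum_aQ^{\ram(\Gamma_a)}.
\]
In particular, if $X(\beta)$ is non-empty, it has dimension $(n+\deg\tr(h_\beta))/2$, and its number of components of this dimension is the leading coefficient of $\tr(h_\beta)$.
\end{prop}

\begin{proof}
Put $x_j=\delta(F_0,F_j)$. Then $x_0=x_n=e$, and by (F3) each step satisfies either $x_j=x_{j-1}s_j$ or $x_j=x_{j-1}>x_{j-1}s_j$. Each such sequence defines a fan, which carries exactly the galleries with these positions. It has one ramification point for each step of the second kind. By \eqref{Eq:hecke}, the same sequences with the same weights compute $\tr(h_\beta)$. The last assertion follows from Proposition~\ref{Prop:tight}.
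\end{proof}

\subsection{The completeness conjecture}

It is conjectured in \cite[Section 4]{FTT} that two minimal weaves on a triangle which carry a common triple of flags are related by the moves.

\begin{prop}\label{Prop:counter}
In type $A_2$ there are two tight weaves with the same boundary which carry a common triple of flags and are not related by any sequence of moves (M1)--(M4).
\end{prop}

\begin{proof}
A flag is a point on a line in the projective plane. Let $s$ change the point and $t$ change the line. Consider three pairwise opposite flags $(p_i,\ell_i)$.

Let $\Gamma_s$ consist of a ramification point labeled $s$, joined to the three sides, and an arc labeled $t$ around each corner. Each side reads $tst$, and the gallery along it is
\[
(p_i,\ell_i),\ (p_i,p_ip_j),\ (p_j,p_ip_j),\ (p_j,\ell_j).
\]
So $\Gamma_s$ carries the triple exactly when the points $p_i$ are collinear. Define $\Gamma_t$ by exchanging $s$ and $t$ and adding a braid vertex on each side to restore the words $tst$. It carries the triple exactly when the lines $\ell_i$ are concurrent.

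Both weaves are tight. Joining three distinct points of a line to a point off that line gives a triple carried by both. Each weave has one ramification point, and the moves preserve this number, so (M1) never applies. The other moves preserve $X(\Gamma)$, and $X(\Gamma_s)\neq X(\Gamma_t)$.
\end{proof}

Here $c_{w_0w_0w_0}=Q^3+Q$. So there are at least two classes with one ramification point, whereas the coefficient of $Q$ is $1$.

\section{Completeness of the moves}

A tight weave $\Gamma$ is \textbf{open} if $X(\Gamma)$ has non-empty interior in $X(\beta)$. Since $X(\Gamma)$ is constructible and irreducible, this means that its closure is an irreducible component. We will show that an open weave is equivalent to a fan. The main step is to move the apex of a fan.

\subsection{Gliding through a bundle}

Suppose that $sw=wt>w$, with $s,t\in S$. We need the following well-known factorization.

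\begin{lemma}\label{Lem:factor}
There are a reduced word $\underline w=u_1\cdots u_k$ and letters $s=s_0,s_1,\dots,s_k=t$ such that each $s_{i-1}u_i\to u_is_i$ is a braid move.
\end{lemma}

\begin{proof}
For $w=e$ there is nothing to prove. Otherwise choose $r\in S$ with $rw<w$, so that $r\neq s$. Both $s$ and $r$ are left descents of $sw=wt$. Hence $m_{sr}<\infty$ and $sw=suw'$ with lengths adding, where $su=us'$ is the longest element of $\langle s,r\rangle$. Then $w=uw'$ and $s'w'=w't>w'$, and we conclude by induction.
\end{proof}

Draw $\underline w$ as a bundle of horizontal strands, read from top to bottom. A vertical strand labeled $s$ can cross the bundle through a column of $k$ braid vertices, and it comes out labeled $t$. Applying (M3) once for each $u_i$ gives the equivalence of Figure~\ref{Fig:glide}.

\begin{figure}[h]
\centering
\begin{tikzpicture}[scale=.9]
\draw[line width=7pt,black!20] (-1.3,0)--(1.3,0);
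\draw[thick] (-.6,1)--(-.6,-.3)--(0,-.7)--(.6,-.3)--(.6,1);
\draw[thick] (0,-.7)--(0,-1.2);
\node[above] at (-.6,1) {$s$}; \node[above] at (.6,1) {$s$};
\node[below] at (0,-1.2) {$t$}; \node[left] at (-1.3,0) {$\underline w$};
\node at (2.2,0) {$\sim$};
\begin{scope}[xshift=4.4cm]
\draw[line width=7pt,black!20] (-1.3,0)--(1.3,0);
\draw[thick] (-.6,1)--(0,.55)--(.6,1); \draw[thick] (0,.55)--(0,-1.2);
\node[above] at (-.6,1) {$s$}; \node[above] at (.6,1) {$s$};
\node[below] at (0,-1.2) {$t$}; \node[right] at (1.3,0) {$\underline w$};
\end{scope}
\end{tikzpicture}
\caption{Gliding a ramification point.}\label{Fig:glide}
\end{figure}

\subsection{Flips in a quadrilateral}

Let $A,B,C,D$ be flags with $\delta(A,B)=s$ and $\delta(C,D)=t$ in $S$. We call this quadrilateral \emph{degenerate} if there is a $w$ with $sw=wt>w$ such that
\[
\delta(B,C)=\delta(A,D)=sw\qquad\text{and}\qquad w\in\{\delta(A,C),\delta(B,D)\}.
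\]

\begin{lemma}\label{Lem:flip}
If the quadrilateral is not degenerate then, for any reduced words on $BC$ and $DA$,
\[
\Delta(C;A,B)\cup\Delta(A;C,D)\ \sim\ \Delta(D;A,B)\cup\Delta(B;C,D).
\]
\end{lemma}

\begin{proof}
Draw $AB$ at the top and $DC$ at the bottom. Let $P$ and $P'$ be the panels of these two sides. Choose $p\in P$ and $p'\in P'$ with $w=\delta(p,p')$ of minimal length, so that $sw>w$ and $wt>w$. By the exchange condition, either $l(swt)=l(w)+2$ or $sw=wt$. By Theorem~\ref{Thm:Tits} we are free to choose the reduced words on the two vertical sides and on the two diagonals.

\medskip
\noindent\underline{Case 1:} $l(swt)=l(w)+2$.

\smallskip\noindent
For $F\in P$ and $F'\in P'$, (F1) gives $\delta(F,F')=s^awt^b$. Here $a=0$ if $F=p$ and $a=1$ otherwise, and similarly for $b$. Use the words $s^a\underline w\,t^b$. Every flag of $P$ projects to $p'$, and every flag of $P'$ projects to $p$. So both weaves consist of the horizontal bundle $\underline w$, the one-color weave of $(p,A,B)$ above it, and the one-color weave of $(p',C,D)$ below it. They are isotopic.

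\medskip
\noindent\underline{Case 2:} $sw=wt$.

\smallskip\noindent
Translate so that $p=F_*$ and $p'=wF_*$. The rank one subgroup of $\cG$ attached to $s$ preserves both panels, acts transitively on each, and has the same stabilizer at $p$ and at $p'$. This gives a bijection $F\mapsto\bar F$ from $P'$ to $P$ such that $\delta(\bar F,F)=w$, while $\delta(E,F)=sw$ for the other $E\in P$. This bijection and its inverse are the projections.

Take $\underline w$ as in Lemma~\ref{Lem:factor} and use the words $\underline w$ and $s\underline w$. The weave $\Delta(C;A,B)$ is the bundle with the one-color weave of $(\bar C,A,B)$ above it. In $\Delta(A;C,D)$ the one-color weave lies below the bundle, and its legs reach the sides $AC$ and $AD$ by crossing the bundle upwards. If it is a ramification point, we glide it as in Figure~\ref{Fig:glide}. In all cases we obtain the one-color weave of $(A,\bar C,\bar D)$ above the bundle, with a single strand crossing down to the base. The other diagonal is treated in the same way.

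It remains to compare the one-color weaves given by the two triangulations of the quadrilateral $(A,B,\bar C,\bar D)$ in $P$. Recall that $A\ne B$ and $\bar C\neq\bar D$. If both equalities $B=\bar C$ and $A=\bar D$ hold, both weaves are a single arc. If exactly one holds, both are a single ramification point.

If neither holds, non-degeneracy says that the four flags are distinct, and the two weaves differ by (M1). The complete weaves on the two sides of this move are tight. Indeed, we cut along the diagonal and then cut off each ramification point by a chord crossing at most one edge. What remains is a pair of braid films.
\end{proof}

\subsection{Moving the apex}

We call $\gamma\in X(\beta)$ \textbf{stable} if all the positions $\delta(F_i,F_j)$ are constant in a neighborhood of $\gamma$. These functions are constructible, so the stable galleries form a dense open subset of $X(\beta)$.

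\begin{prop}\label{Prop:apex}
If $\gamma$ is stable, all the fans $\Fan_i(\gamma)$ are equivalent.
\end{prop}

\begin{proof}
It suffices to compare the fans at $A=F_0$ and $B=F_1$. For $1\le k\le n$, let $\Gamma_k$ be glued from
\[
\Delta(B;F_j,F_{j+1})\ \ (1\le j<k),\qquad \Delta(F_k;A,B),\qquad \Delta(A;F_j,F_{j+1})\ \ (k\le j<n).
\]
Then $\Gamma_1=\Fan_0(\gamma)$ and $\Gamma_n=\Fan_1(\gamma)$. The weaves $\Gamma_k$ and $\Gamma_{k+1}$ differ by the flip of Lemma~\ref{Lem:flip} with $C=F_k$ and $D=F_{k+1}$. So we must show that this quadrilateral is not degenerate.

Suppose that it is. Reversing the gallery if necessary, we may assume that $\delta(A,C)=w$. Normalize $B=F_*$ and $C=swF_*$. Then $A=sF_*$ by (F1). The group $U_s$ fixes $B$. It also fixes $wF_*$, since $sw>w$. Hence it preserves the $t$-panel of $wF_*$, which contains $C=wtF_*$ and $D$.

Apply an element $\xi\in U_s$ to $F_1,\dots,F_k$ and leave the other flags unchanged. As long as $\xi C\ne D$, the result is again a closed gallery of type $\beta$. This defines an irreducible curve through $\gamma$ in $X(\beta)$. For $\xi\neq1$ we have $\delta(A,\xi A)=s$ and $\delta(\xi A,\xi C)=w$. Therefore $\delta(A,\xi C)=sw\ne\delta(A,C)$, which contradicts stability.
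\end{proof}

\begin{thm}\label{Thm:disc}
The map $\Gamma\mapsto\overline{X(\Gamma)}$ is a bijection from the equivalence classes of open tight weaves with boundary word $\beta$ to the irreducible components of $X(\beta)$. Every such class contains a fan based at any given vertex.
\end{thm}

\begin{proof}
The map is well defined by Corollary~\ref{Coro:invariant}. It is surjective because each component contains a dense stratum of Proposition~\ref{Prop:fans}.

We claim that if $\Gamma$ is open and tight, then $\Gamma\sim\Fan_i(\gamma)$ for general $\gamma\in X(\Gamma)$ and all $i$. A general $\gamma$ is stable, so by Proposition~\ref{Prop:apex} it suffices to treat one $i$. We use induction on the number of cuts. An elementary weave is itself a fan.

Otherwise let a chord with reduced word $\underline w$, from the vertex $i$ to the vertex $j$, cut $\Gamma$ into tight weaves $\Gamma_1,\Gamma_2$ with boundary words $\beta_1,\beta_2$. By \eqref{Eq:product} we have $X(\beta_a)\simeq U_w\times V_a$ for $a=1,2$, and
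\[
\{\gamma\in X(\beta):\delta(F_i,F_j)=w\}\simeq U_w\times V_1\times V_2 .
\]
By \eqref{Eq:glue}, $X(\Gamma)$ is the subset $U_w\times Y_1\times Y_2$. It has non-empty interior, and the projections of a product are open maps. Hence each $Y_a$ has non-empty interior in $V_a$, that is, $\Gamma_1$ and $\Gamma_2$ are open.

A general $\gamma\in X(\Gamma)$ restricts to general galleries $\gamma_a\in X(\Gamma_a)$. By induction $\Gamma_a\sim\Fan_i(\gamma_a)$. In these two fans, use the prefixes of $\underline w$ for the chords ending on the cut. The triangles based on the cut then consist of parallel strands, and the union of the two fans is $\Fan_i(\gamma)$. This proves the claim.

Finally, two open tight weaves with the same closure carry a common general $\gamma$. Both are then equivalent to $\Fan_0(\gamma)$.
\end{proof}

There are countably many tight weaves up to isotopy, and those that are not open carry nowhere dense sets. So the theorem implies the completeness conjecture for tight weaves and very general triples of flags, with arbitrary prescribed relative positions.

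We call a component of $X(\beta)$ of maximal dimension a \emph{top component}.

\begin{coro}\label{Coro:top}
A tight weave with boundary word $\beta$ has at most $\deg\tr(h_\beta)$ ramification points. The weaves attaining this bound are open, and their classes correspond bijectively to the top components of $X(\beta)$.
\end{coro}

\begin{proof}
Compare the dimensions in Propositions~\ref{Prop:tight} and~\ref{Prop:fans}, and apply Theorem~\ref{Thm:disc}.
\end{proof}

\section{Higher laminations for ciliated surfaces}\label{Sec:surfaces}

\subsection{Definition}

Let $\Sigma$ be a connected ciliated surface admitting a triangulation \cite{FTT}. The vertices of a triangulation are the marked points, that is, the punctures and the cilia. Fix a reduced word on each boundary segment. All weaves will have these boundary words, and isotopies fix the marked points.

A weave on $\Sigma$ is \textbf{tight} if some set of reduced arcs, forming part of a triangulation, cuts $\Sigma$ into unpunctured polygons on each of which the weave is tight. It is \emph{adapted} to a triangulation $\T$ if the edges of $\T$ form such a set.

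The state sum of \cite{FTT} is $\sum\prod_f c_f$. The sum runs over the labelings of the inner edges of $\T$ by $W$, where reversing an edge inverts its label, and $c_f$ is the structure constant of the face $f$. Let $d$ be the supremum of the degrees in $Q$ of its terms. A flip preserves the sum over the label of the flipped edge, and all coefficients are non-negative. Since any two triangulations are related by flips \cite{Hat}, $d$ does not depend on $\T$.

We assume that some term is non-zero and that $d<\infty$. The second condition holds for finite $W$, and also for affine $W$, as we recall in Section~\ref{Sec:affine}. By Corollary~\ref{Coro:top}, applied to each polygon, $d$ is the largest number of ramification points of a tight weave on $\Sigma$.

\begin{definition}
A \textbf{higher lamination} is an equivalence class of tight weaves on $\Sigma$ with $d$ ramification points. We write $\cL(\Sigma,W)$ for the set of higher laminations.
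\end{definition}

A \emph{state} on $\T$ is a labeling whose term has degree $d$, together with a top component of $X(x,y,z)$ for each face with labels $x,y,z$. A weave adapted to $\T$ with $d$ ramification points has a state: its labels are read along the edges, and its components are the closures of the sets carried by its triangles.

\begin{thm}\label{Thm:surface}
Let $\T$ be any triangulation of $\Sigma$. Every higher lamination has a representative adapted to $\T$, and taking its state gives a bijection from $\cL(\Sigma,W)$ to the set of states on $\T$. In particular, the number of higher laminations with given labels is the coefficient of $Q^d$ in $\prod_fc_f$.
\end{thm}

\subsection{An invariant of higher laminations}

An equivalence can move a weave arbitrarily around the surface, so we need an invariant that does not refer to $\T$. Let $\widetilde\Sigma$ be the universal cover of the complement of the punctures. Each lift of a marked point determines a face of the lifted weave $\widetilde\Gamma$. We consider all valid configurations of $\widetilde\Gamma$, with no equivariance condition. For a finite set $I$ of lifted marked points, let $Z_I(\Gamma)$ be the closure of the set of their restrictions to $I$, with one flag normalized.

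\begin{lemma}\label{Lem:Z}
Equivalent tight weaves on $\Sigma$ have the same sets $Z_I$.
\end{lemma}

\begin{proof}
Isotopies and the moves (M2)--(M4) preserve the set of restrictions, by Lemma~\ref{Lem:exact}. Let $\Gamma$ and $\Gamma'$ be tight and related by (M1) at an edge $\varepsilon$. By symmetry it suffices to prove $Z_I(\Gamma)\subset Z_I(\Gamma')$.

The polygons on which $\Gamma$ is tight lift to a tiling of $\widetilde\Sigma$ whose dual graph is a tree. Exhaust it by finite connected unions $D_1\subset D_2\subset\cdots$, with $I$ among the corners of $D_1$. Each $D_j$ is a disc on which $\widetilde\Gamma$ is tight. Let $M_j$ be its variety of valid configurations. By Proposition~\ref{Prop:tight}, the $M_j$ are irreducible and the maps $M_{j+1}\to M_j$ are surjective. In particular, $Z_I(\Gamma)$ is the closure of the image of $M_1$.

Choose a countable algebraically closed field $K\subset\C$ over which these varieties and maps, as well as $Z_I(\Gamma')$, are defined. Since $\C$ has infinite transcendence degree over $K$, a $K$-generic point of $M_j$ lifts to a $K$-generic point of $M_{j+1}$. We obtain a valid configuration of $\widetilde\Gamma$ that is $K$-generic on every $D_j$. By Lemma~\ref{Lem:regular} it is regular at every lift of $\varepsilon$, so it is valid for $\widetilde\Gamma'$. Its restriction to $I$ is thus a $K$-generic point of $Z_I(\Gamma)$ which lies in $Z_I(\Gamma')$.
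\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:surface}]
Given a state, choose reduced words for its labels. In each face choose a tight weave representing the given component, using Corollary~\ref{Coro:top}. Gluing these gives an adapted weave with $d$ ramification points. By Theorems~\ref{Thm:Tits} and~\ref{Thm:disc}, its class does not depend on the choices. We show that this map from states to $\cL(\Sigma,W)$ is bijective.

Let $\Gamma$ be tight with $d$ ramification points. On each of its polygons it attains the bound of Corollary~\ref{Coro:top}, since otherwise we could replace that piece and exceed $d$. By Theorem~\ref{Thm:disc}, each piece is equivalent to a fan based at a corner. A fan has reduced chords to all the other corners, with tight pieces between them. So $\Gamma$ is equivalent to a weave adapted to some triangulation.

Now consider a flip of this triangulation, and apply the same argument to its quadrilateral, with the fan based at an end of the new diagonal. We get an equivalent weave adapted to the flipped triangulation. After finitely many flips we reach $\T$. This proves surjectivity.

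Let $\Gamma$ be adapted to $\T$, and let $I$ be the set of corners of a lift of a face $f$. Every valid configuration on this lift extends to $\widetilde\Sigma$, by Proposition~\ref{Prop:tight}. So $Z_I(\Gamma)$ is the closure of the set of triples carried by $\Gamma|_f$. It determines the labels of $f$, as the generic relative positions, and it determines the component attached to $f$. By Lemma~\ref{Lem:Z}, equivalent adapted weaves therefore have the same state. This proves injectivity.

The counting statement follows from Proposition~\ref{Prop:fans}.
\end{proof}

The proof shows that the label $\delta(\Lambda,a)\in W$ of a higher lamination $\Lambda$ on an oriented edge $a$ does not depend on the triangulation containing $a$. It is the generic relative position of the flags at the ends of a lift of $a$. Its length is the least number of crossings of $a$ with a representative of $\Lambda$, since these crossings give a gallery between the two flags. Thus $\delta(\Lambda,a)$ refines the geometric intersection number.

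\begin{Remark}
The terms of lower degree have no such intrinsic meaning. Take $W=\{e,s\}$ and a pentagon with all sides labeled $s$. The state sum is $Q^3+2Q$. For each triangulation, the two terms $Q$ have the labels $(e,s)$ and $(s,e)$ on its two diagonals. An object of degree one with a label on every diagonal would therefore be a proper $2$-coloring of the $5$-cycle of diagonals, and there is none.
\end{Remark}

\section{Affine Weyl groups and tropical points}\label{Sec:affine}

\subsection{Dominant laminations}

Let $G$ be a simply connected simple complex group, with root system $\Phi$ and Weyl group $W_0$. Put $N=|\Phi|/2$ and let $\rho$ be the half sum of the positive roots. Let $W$ be the affine Weyl group. Then $\cB$ is the affine flag variety. It fibers over the affine Grassmannian by a map $\pi:\cB\to\Gr$, whose fibers are flag varieties of $G$, of dimension $N$.

The relative position of two points of $\Gr$ is a dominant element $\lambda$ of the coroot lattice. It is also the highest weight of an irreducible representation $V_\lambda$ of the adjoint group $G^\vee$. Let $n_\lambda$ be the longest element of the corresponding double coset of $W_0$ in $W$. Its length is $N+\langle2\rho,\lambda\rangle$.

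Let $\Sigma$ have genus $g$, $k\ge1$ punctures and no boundary, with $2g-2+k>0$. By \cite[Theorem 7.2]{Lus} we have $\deg c_{xyz}\le N$ for all $x,y,z\in W$. Equality holds when all three labels are the longest element of $W_0$. A triangulation has $4g-4+2k$ faces, so
\[
d=|\Phi|\,(2g-2+k).
\]

\begin{definition}
A higher lamination $\Lambda$ is \textbf{dominant} if every label $\delta(\Lambda,a)$ is of the form $n_\lambda$. We write $\cL^+(\Sigma,W)$ for the set of dominant laminations.
\end{definition}

Let $\Gr(\lambda_1,\dots,\lambda_n)$ be the variety of closed $n$-gons in $\Gr$ with successive positions $\lambda_i$ and first vertex at the base point. By the geometric Satake correspondence \cite{MV,Hai}, its dimension is at most $\langle\rho,\sum\lambda_i\rangle$, and its components of exactly this dimension index a basis of $(V_{\lambda_1}\otimes\cdots\otimes V_{\lambda_n})^{G^\vee}$. We call them \emph{Satake components}.

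\begin{lemma}\label{Lem:Satake}
The map $\cM\mapsto\pi^{-1}(\cM)\cap X(n_\lambda,n_\mu,n_\nu)$ is a bijection from the Satake components of $\Gr(\lambda,\mu,\nu)$ to the components represented by tight weaves with $N$ ramification points.
\end{lemma}

\begin{proof}
The triples of flags with $F_0=F_*$ which lie over $\Gr(\lambda,\mu,\nu)$ form a bundle with irreducible fibers of dimension $2N$. The variety $X(n_\lambda,n_\mu,n_\nu)$ is an open subset of this bundle.

This subset meets the preimage of every component $\cM$. Indeed, general flags over a given triangle have longest relative positions. The stabilizer of the base point of $\Gr$ is connected, so it preserves $\cM$, and it can move the first flag to $F_*$. Hence components correspond bijectively, and dimensions increase by $2N$. Finally,
\[
2N+\langle\rho,\lambda+\mu+\nu\rangle=\tfrac12\big(l(n_\lambda)+l(n_\mu)+l(n_\nu)+N\big),
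\]
and we conclude by Proposition~\ref{Prop:tight} and Theorem~\ref{Thm:disc}.
\end{proof}

\subsection{Positive tropical points}

We recall what we need from Goncharov and Shen \cite[Sections 2 and 10]{GS}. Let $\Conf_n^+$ be the set of integral tropical points of the space of configurations of $n$ decorated flags of $G$ at which their tropicalized potential is non-negative. Such a point has a dominant coweight on each side and diagonal of the $n$-gon, and it restricts to a point of $\Conf_3^+$ on each triangle.

Given a triangulation of $\Sigma$, a point of $\cA^+_{G,\Sigma}(\Z^t)$ is a choice of a point of $\Conf_3^+$ for each face, with matching coweights on the edges. In the same way, each triangulation of a quadrilateral identifies $\Conf_4^+$ with the set of matching pairs. Comparing these two identifications gives the transition map for a flip.

\begin{thm}[Goncharov--Shen]\label{Thm:GS}
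There is a cyclically invariant bijection $\ell\mapsto\cM_\ell$ from the points of $\Conf_n^+$ with side coweights $\lambda_1,\dots,\lambda_n$ to the Satake components of $\Gr(\lambda_1,\dots,\lambda_n)$. If $\ell'$ is the restriction of $\ell$ to a triangle, forgetting the other vertices gives a dominant rational map from $\cM_\ell$ to $\cM_{\ell'}$.
\end{thm}

The second assertion is part of their construction. The component $\cM_\ell$ is obtained from general configurations of decorated flags over $\C((z))$ with valuation $\ell$. The point of $\Gr$ at a vertex is computed from the decorated flag at that vertex together with any one of the others.

\begin{thm}\label{Thm:main}
There is a canonical bijection
\[
\cA^+_{G,\Sigma}(\Z^t)\ \simeq\ \cL^+(\Sigma,W),
\]
which is equivariant under the mapping class group. If a tropical point has coweight $\lambda$ on an edge, its lamination has label $n_\lambda$ there.
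\end{thm}

\begin{proof}
Fix a triangulation $\T$. By Theorem~\ref{Thm:GS} and Lemma~\ref{Lem:Satake}, the positive tropical points correspond bijectively to the states on $\T$ with all labels of the form $n_\lambda$. By Theorem~\ref{Thm:surface} we get a bijection $\ell\mapsto\Lambda_\T(\ell)$ onto the set of laminations whose labels on $\T$ have this form. We claim that $\Lambda_\T(\ell)=\Lambda_{\T'}(\ell)$ whenever $\T'$ is a flip of $\T$.

Put $\Lambda=\Lambda_\T(\ell)$, and let $I$ be the set of corners of a lift of the quadrilateral of the flip. Let $\ell_I\in\Conf^+_4$ be the restriction of $\ell$, and let $\ell_1,\ell_2$ be its restrictions to the two faces of $\T$. Let $C$ be the set of quadruples of flags whose two triangles lie in the components given by the state of $\Lambda$. As in \eqref{Eq:glue}, $C$ is a product of irreducible varieties, and the quadruples carried by an adapted weave are dense in it. Hence $\overline C=Z_I(\Lambda)$.

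By Lemma~\ref{Lem:Satake}, $C$ is defined by two conditions: the two triangles lie over $\cM_{\ell_1}$ and $\cM_{\ell_2}$, and the five edges have longest relative positions. So we stay in $C$ when we replace the four flags by general flags in the same fibers of $\pi$. This makes the position along the new diagonal longest in its double coset. By semicontinuity, the label of $\Lambda$ on the new diagonal is of the form $n_\lambda$.

By Theorem~\ref{Thm:GS}, a general point of $\cM_{\ell_I}$ has its two triangles in $\cM_{\ell_1}$ and $\cM_{\ell_2}$, so it lifts to $C$. Thus $\pi(C)$ is an irreducible subset of $\Gr(\lambda_1,\dots,\lambda_4)$ which contains a dense subset of the component $\cM_{\ell_I}$. It is therefore dense in this component.

Now project to either of the two new faces, and let $\ell'$ be the restriction of $\ell_I$ to it. Using Theorem~\ref{Thm:GS} again, the component attached to this face by $\Lambda$ lies over $\cM_{\ell'}$. On the other faces nothing has changed. So $\Lambda$ and $\Lambda_{\T'}(\ell)$ have the same state on $\T'$, which proves the claim.

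It follows that $\Lambda_\T(\ell)$ is independent of $\T$. In particular it is dominant, and every dominant lamination is obtained exactly once. A diffeomorphism $\varphi$ satisfies $\varphi\,\Lambda_\T(\ell)=\Lambda_{\varphi\T}(\varphi\ell)$, which gives the equivariance.
\end{proof}

The proof also shows that dominance can be tested on a single triangulation.

\begin{coro}
The set $\cL^+(\Sigma,W)$ indexes a basis of the regular functions on the character variety $\Loc_{G^\vee}(\Sigma)$.
\end{coro}

\begin{proof}
This is the basis of \cite{GS}. The surface retracts onto the graph dual to $\T$, so the Peter--Weyl theorem gives
\[
\C[\Loc_{G^\vee}(\Sigma)]=\bigoplus\ \bigotimes_f\,(V_{\lambda_f}\otimes V_{\mu_f}\otimes V_{\nu_f})^{G^\vee}.
\]
The sum runs over the labelings of the edges by dominant coweights, and $\lambda_f,\mu_f,\nu_f$ are the labels read around $f$. Choosing a Satake component in each face selects a basis vector. These choices are exactly the states of the dominant laminations.
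\end{proof}

\begin{example}
Let $G=\mathrm{SL}_2$, so that $W$ is the infinite dihedral group on $s,t$ with $W_0=\{e,s\}$, and $n_a=s(ts)^a$. There are no braid vertices, and (M1) is the only move. A triangle with labels $n_a,n_b,n_c$ has a tight weave with one ramification point exactly when $a,b,c$ satisfy the triangle inequalities. This weave has $a+b-c$, $b+c-a$ and $c+a-b$ arcs around the corners. Apart from the three corner faces, its faces are strips. On $\Sigma$ the strips close up into annuli, whose cores form a multicurve meeting an edge labeled $n_a$ in $2a$ points. We recover the multicurves with even intersection numbers, which index the usual basis of functions for $\mathrm{PGL}_2$.
\end{example}

\section{Perspectives}

We close with three questions that this paper does not answer.

\paragraph{Minimal weaves.}
Tightness is a sufficient condition for minimality, and we have not classified all minimal weaves. We also do not know whether the equivalence classes of open tight weaves stay the same when (M1) is allowed between arbitrary weaves.

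\paragraph{Functions.}
The set $\cL^+(\Sigma,W)$ is intrinsic, but the function attached above to a lamination is defined using a triangulation. It would be desirable to read a function directly from the weave, as one takes the product of traces along a multicurve.

\paragraph{Closed surfaces.}
Weaves and their moves make sense without punctures. The expected number $|\Phi|(2g-2)$ of ramification points is then the number of branch points of a generic cameral cover in the Hitchin system. Our cuts start at marked points, so this case needs another definition of tightness.

\end{document}
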